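\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{exa}[theo]{Example}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{fact}[theo]{Fact}

\newcommand{\pr}{\noindent{\bf Proof:} }
\newcommand{\qed}{\nolinebreak\hfill$\Box$\par\medskip}
\newcommand{\smallqed}{\nolinebreak\hfill$\dashv$\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Fact #1:}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\rv}{\mathrm{rv}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{{\normalsize\bf A TRICHOTOMY THEOREM FOR GEOMETRIC $C$-MINIMAL STRUCTURES}}
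\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Zilber's trichotomy for dense $C$-minimal structures in which algebraic closure has the exchange property. If such a structure is saturated and not linear, then the cones at some node of its canonical tree form an interpretable algebraically closed field. If it is moreover definably complete, then some thick cone is the valuation ring of a definable algebraically closed valued field. No algebraic structure and no condition on the tree are assumed. It follows that dense geometric $C$-minimal structures which are $\aleph_0$-categorical, or whose tree has bounded branching, are linear.
\end{abstract}

\section{Introduction}

$C$-minimal structures \cite{HM,MS} are to valued fields what o-minimal structures are to ordered fields. Those which are $\aleph_0$-categorical and carry nothing but their $C$-relation have been classified by Delon and Mourgues \cite{DMo}. In a richer language groups and fields appear, and one wants to know whether they account for all the complexity of algebraic closure. For o-minimal structures the answer is the trichotomy theorem of Peterzil and Starchenko \cite{PeS}. We prove here its $C$-minimal counterpart.

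Two hypotheses belong to the problem. The structure must be \emph{geometric}, so that algebraic closure is a pregeometry. It must also be \emph{dense}, that is, without isolated points: otherwise Hrushovski's strongly minimal set \cite{H}, with the trivial $C$-relation, is a counterexample. A geometric structure is \emph{linear} if it has no two-dimensional family of plane curves (Definition \ref{linear}). It is \emph{definably complete} if definable Cauchy chains of cones converge (Definition \ref{metric}).

\medskip\noindent{\bf Theorem.} {\it Let $\CM$ be a sufficiently saturated, dense, geometric $C$-minimal structure which is not linear. There is a thick cone $V$ such that the cones at the basis of $V$ form an interpretable algebraically closed field. If $\CM$ is definably complete, then $V$ is the valuation ring of a definable algebraically closed valued field, whose valuation induces the given $C$-relation on $V$.}\medskip

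Earlier work on this problem produced groups. Maalouf \cite{M1,M2} defined an infinite group in the non-trivial locally modular case. Castle and Hasson \cite{CH} constructed type-definable groups in a wide class of linear topological structures. Delon and Maalouf \cite{DMa}, who raise the question of the trichotomy, found a group without linearity, under two further hypotheses: every definable chain of cones has a non-empty intersection, and no bounded interval of the tree is in definable bijection with an unbounded one. Our theorem weakens the first hypothesis and removes the second. To our knowledge no field had been constructed in this setting. The trichotomy of Castle, Hasson and Ye \cite{CHY} concerns a different situation, where an ambient valued field is given.

We follow \cite{PeS} and \cite{DMa} in composing germs of curves up to tangency. Two obstacles have no o-minimal analogue. First, the tree might branch finitely. We exclude this by counting cones along the secants of a parabola. Second, a bounded definable function need not have a limit, so tangents might not exist. We show that non-linearity itself forces limits to exist to every fixed precision. The idea of this step comes from Johnson's analysis of the sort $\RV$ in $C$-minimal fields \cite{J1}; here it must be carried out before any field, or even any group, is available. We then obtain one ring for each precision, and the coarsest is the residue field.

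Definable completeness is used only to pass to the limit of these rings. It can fail even in $C$-minimal fields \cite{D2}, and a similar passage to a completion is needed for derivatives in weakly o-minimal fields \cite{J2,AHHJP}. We do not know whether a field of real tuples can be defined without it.

Section 2 contains preliminaries. In Section 3 we put a two-dimensional family of curves into a normal form, called a local plane. Section 4 shows that local planes branch infinitely, and Section 5 that limits exist in them. The field is constructed in Section 6. Section 7 states the trichotomy and its consequences.

\section{Preliminaries}

\subsection{$C$-minimal structures}

We use the vocabulary of \cite{D1,DMo}. The set $M$ is the set of leaves of its canonical tree, $br(c)$ is the branch of the leaf $c$, and $C(x,y,z)$ means $y\wedge z>x\wedge y$. A \emph{ball} is a cone or a thick cone at a node, and we identify a node with its thick cone. A \emph{box} is a product of balls, and ``near $a$'' means ``in some box around $a$''. For a node $\gamma<c$, the \emph{sphere} $S_\gamma(c)$ is $\{x;\ x\wedge c=\gamma\}$. Its \emph{cones} are the cones at $\gamma$ which do not contain $c$. A set $X$ \emph{splits} $Y$ if $Y\cap X$ and $Y\setminus X$ are both non-empty.

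{\bf Throughout the paper $\CM$ is $C$-minimal, dense (all cones are infinite) and geometric.} It is $\kappa$-saturated and strongly $\kappa$-homogeneous for a large $\kappa$, and sets of parameters have size less than $\kappa$. We fix an elementary extension $\CN$ with the same properties for a cardinal greater than $|M|$. Definable sets may live in imaginary sorts.

\begin{fact}\label{basic}
\begin{enumerate}
\item For a definable family of subsets of $M$ there is $n$ such that each member is a Boolean combination of at most $n$ balls and points. Such a set splits at most $n$ pairwise disjoint balls, and at most $n$ spheres with a given centre. It contains or avoids a punctured neighbourhood of any $c\in M$. Hence ``$x\neq c$ lies in every ball of $M$ around $c$'' is a complete type over $M$, denoted $c^+$, which is invariant over $c$.
\item The set of cones at a node is finite or strongly minimal.
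\item Each $br(c)$ is o-minimal \cite[Lemma 2.7]{HM}. Hence \cite[Section 4]{PiS} definable closure on it has the exchange property, and the monotonicity theorem holds: a definable function is piecewise constant or a strictly monotone bijection between intervals. Density of the order is not required.
\item Near all but finitely many points of its domain, a definable partial function $M\to M$ is constant, or is injective and preserves $C$ and $\neg C$ \cite[Section 3]{HM}.
\item $\CM$ is dp-minimal \cite{DGL}. In particular there are no uniformly definable sets $X_i,Y_j\subseteq M$ $(i,j\in\omega)$ and integer $n$ such that every $X_i$ meets every $Y_j$, while no point lies in more than $n$ of the $X_i$ or in more than $n$ of the $Y_j$.
\end{enumerate}
\end{fact}

\begin{lem}\label{sphere}
Let $c,d\in M$ belong to a set $B\subseteq M^{eq}$ of parameters, let $\Lambda=br(d)$, and let $\gamma<c$ be a node outside $\acl(B)$. Then all points of $S_\gamma(c)$ have the same type over $B\cup\{\gamma\}\cup\Lambda$. So every function into $\Lambda$ definable over this set is constant on $S_\gamma(c)$. Any definable function $M\to\Lambda$ is constant on all but finitely many spheres of centre $c$.
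\end{lem}
\pr
On $S_\gamma(c)$ a formula $\psi(x,\gamma)$ over $B$ is equivalent to $\psi(x,x\wedge c)$. The latter splits only finitely many spheres of centre $c$, whose nodes are then in $\acl(B)$. So all points of $S_\gamma(c)$ have the same type over $B\gamma$. Given a finite tuple $\eta$ from $\Lambda$, let $\eta'$ be a maximal subtuple independent over $B\gamma$. Then $\eta\subseteq\dcl(B\gamma\eta')$, and $\gamma\notin\acl(B\eta')$ by exchange in the o-minimal ordered sum of $br(c)$ and $\Lambda$. Apply the first part to $B\eta'$. The last assertion follows by compactness.
\qed

\subsection{Generic points}

The letter $A$ denotes a set of parameters from $M$. A tuple $a\in M^n$ is \emph{generic} over $A$ if it is algebraically independent over $A$. As cones are infinite, every ball can be defined from two points generic over $Aa$. By exchange, $a$ stays generic when they are added to $A$. We call this \emph{naming} the ball. If $b\in M$ is algebraic over $Aa$, naming a small ball around $b$ makes $b$ definable over $Aa$.

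Exchange also shows that the infinite fibres of an $A$-definable function $M\to M$ lie over $\acl(A)$. A fibre is infinite iff it contains a ball, which is a definable condition. So {\bf only finitely many fibres are infinite}.

\begin{lem}\label{generic}
Let $a\in M^n$ be generic over $A$, and let $\eps$ be a tuple from $N^{eq}$ whose type over $M$ is $A$-invariant. Let $\varphi$ be an $A\eps$-definable function on $N^n$, with values either in $\{0,1\}$ or in $br(d)$ for some $d\in A$. Then $\varphi$ is constant on $W(N)$ for some box $W$ of $M$ around $a$.
\end{lem}
\pr
Let $n=1$. Definable subsets of $M$ have finite boundary, so by saturation some ball of $M$ around $a$ consists of realizations of $\tp(a/A)$. By Lemma \ref{sphere} in $\CN$, this ball contains a sphere $S$ of $M$, of centre $a$, such that $\varphi$ is constant on $S(N)$. Hence the conclusion holds for any $a'\in S(M)$ in place of $a$. An automorphism of $\CM$ over $A$ sends $a'$ to $a$, and it preserves $\tp(\eps/M)$.

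For $n>1$, this case gives a ball $W_n\ni a_n$ on which $\varphi(a_1,\dots,a_{n-1},\cdot)$ is constant. Name $W_n$. Apply the induction hypothesis to the set of $y$ such that $\varphi(y,\cdot)$ is constant on $W_n$, and to the function giving this constant.
\qed

\begin{cor}\label{spread}
Let $a\in M^n$ be generic over $A$.
\begin{enumerate}
\item An $A$-definable set containing $a$ contains a box around $a$. An $A$-definable function into $M$ is continuous at $a$.
\item If a formula $\psi(a,x')$ over $A$ holds for all $x'\neq a_1$ near $a_1$, then $\psi(x,x')$ holds for all $x$ near $a$ and all $x'\neq x_1$ near $a_1$.
\item If $n=1$, $f:M\to M$ is $A$-definable and $f(a)\notin\acl(A)$, then $f$ maps each small enough thick cone around $a$ $C$-isomorphically onto a thick cone.
\end{enumerate}
\end{cor}
\pr
For 1, take $\eps$ empty; for continuity, name a ball around the value. For 2, name a ball witnessing the hypothesis and apply 1 (compare \cite[Lemma 2.2]{DMa}). In 3, $f$ is not constant near $a$, so it is a $C$-embedding on a ball around $a$. Name this ball. Its image contains a neighbourhood of $f(a)$ by 1, and we conclude by continuity.
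\qed

\section{Local planes}

\subsection{Webs and metrics}

\begin{defi}\label{linear}
A definable family $(X_z)_{z\in Z}$, $Z\subseteq M^n$, of one-dimensional subsets of $M^2$ is \emph{almost normal} if, for each $z$, $X_z\cap X_{z'}$ is infinite for only finitely many $z'$. We call $\CM$ \emph{linear} if $\dim Z\leq1$ for all such families. We call it \emph{trivial} if the algebraic closure of a non-empty set is the union of those of its points.
\end{defi}
See \cite{BV} for the relation of linearity with weak local modularity and weak one-basedness.

\begin{defi}
A \emph{web} is an $A$-definable function $F$, defined near a point $(t_0,u_0,x_0)$, such that any three of $t_0,u_0,x_0$ and $y_0:=F(t_0,u_0,x_0)$ are generic over $A$. It is \emph{proper} if, for $(t,u)\neq(t_0,u_0)$ near $(t_0,u_0)$, the functions $F(t,u,\cdot)$ and $F(t_0,u_0,\cdot)$ have different germs at $x_0$.
\end{defi}

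\begin{lem}\label{web}
If $\CM$ is not linear, it has a proper web.
\end{lem}
\pr
Take an $A$-definable almost normal family with $\dim Z\geq2$. Enlarging $A$, we find $z\in Z$ of dimension $2$ over $A$. Let $t_0,u_0$ be coordinates of $z$ forming a basis. Choose $(x_0,y_0)\in X_z$ not algebraic over $Az$. Exchanging the axes if necessary, $x_0$ is generic over $Az$. After naming balls, $z=\zeta(t_0,u_0)$ and $y_0=F(t_0,u_0,x_0)$ for $A$-definable $\zeta$ and $F$. Near the base point, $\zeta$ is injective and $(x,F(t,u,x))\in X_{\zeta(t,u)}$. So the condition of properness follows from almost normality.

If $y_0$ were algebraic over $At_0x_0$ or over $Au_0x_0$, then by Corollary \ref{spread} $F$ would be locally independent of $u$ or of $t$, against properness. If $y_0\in\acl(At_0u_0)$, then $F$ is locally independent of $x$. Since $(t_0,x_0,y_0)$ is generic, each $t$ near $t_0$ has some $u$ near $u_0$ with $F(t,u,x_0)=y_0$, and properness fails again.
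\qed

\begin{defi}\label{metric}
Let $\Gamma=[o,\infty[$ be an interval of the tree, from a node $o$ to a leaf denoted $\infty$. A \emph{metric} on a thick cone $V$ is a definable symmetric map $v:V^2\to\Gamma\cup\{\infty\}$ such that each $v(x,\cdot)$ is onto, $v(x,y)=\infty$ iff $x=y$, and $C(z,x,y)$ iff $v(x,y)>v(x,z)$.

We call $\CM$ \emph{definably complete} if, for every metric, every definable chain of cones of $V$ whose radii are cofinal in $\Gamma$ has a non-empty intersection.
\end{defi}
The cones and thick cones inside $V$ are the open balls $B_{>\gamma}(x)$ and closed balls $B_{\geq\gamma}(x)$, of \emph{radius} $\gamma\in\Gamma$. We index spheres by their radius too.

\begin{lem}\label{isom}
Let $F$ be a web. After enlarging $A$, keeping the base point generic, there are thick cones $V_1,\dots,V_4$ around $t_0,u_0,x_0,y_0$, with metrics into the same $\Gamma$, all $A$-definable, such that $F:V_1\times V_2\times V_3\to V_4$ is a bijective isometry in each variable.
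\end{lem}
\pr
After naming balls, $y=F(t,u,x)$ is solved near the base point by $A$-definable functions $u=U(t,x,y)$ and $x=X(t,u,y)$, and likewise for $t$.

We first find a metric near $y_0$. Put $h_z=X(t_0,U(t_0,x_0,z),\cdot)$, so that $h_z(z)=x_0$. By Corollary \ref{spread}, $h_{y_0}$ maps a thick cone around $y_0$ $C$-isomorphically onto a thick cone. Name these two. As $y_0$ is generic over $At_0x_0$, the same holds for $h_z$ with $z$ near $y_0$. Put $v(z,z')=h_z(z')\wedge x_0$. By Corollary \ref{spread}(2), a single one of the relations $<,=,>$ holds between $v(z,z')$ and $v(z',z)$ for all distinct $z,z'$ near $y_0$. It can only be equality. On a small thick cone around $y_0$, the range of $v(z,\cdot)$ is a final segment of $br(x_0)$. Its least element is $v(z,z')$ for any $z'$ in another cone at the basis, so by symmetry it does not depend on $z$. Thus $v$ is a metric, defined over parameters over which $y_0$ is generic. Move these parameters by an automorphism over $Ay_0$ so that they become independent from $(t_0,u_0,x_0)$ over $Ay_0$, and add them to $A$.

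Now apply Lemma \ref{generic} over $At_0$, with $\eps\models t_0^+$, to $(u,x)\mapsto v(F(t_0,u,x),F(\eps,u,x))$, and then Corollary \ref{spread}(2). We find that, near the base point, $v(F(t,u,x),F(t',u,x))$ depends only on $(t,t')$. By Corollary \ref{spread}(3) it is a metric near $t_0$. Do the same for $u$ and $x$, and let the $V_i$ be the closed balls of one large radius $o$ around the base points. Then $F$ maps $V_1\times V_2\times V_3$ into $V_4$. If $(t,x,y)\in V_1\times V_3\times V_4$, then $u=U(t,x,y)$ is near $u_0$ by continuity, so $v(u,u_0)=v(y,F(t,u_0,x))\geq o$. This gives surjectivity in $u$, and the other variables are alike.
\qed

We write $v$ for all four metrics. \emph{Raising} $o$ means shrinking the $V_i$ to a larger common radius and naming them. A \emph{line of slope} $t$ is a function $F(t,u,\cdot)$. The unique line of slope $t$ through $(x,y)$ is denoted $\ell_{t,x,y}$.

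\begin{lem}\label{lambda}
After raising $o$, there are definable functions $\rho:\Gamma\to\Gamma$ and $\lambda$, with values in $\Gamma\cup\{\infty\}$, such that for $t\neq t'$, $x\neq x'$ and $v(x,x')>\rho(v(t,t'))$,
$$v(\ell_{t,x,y}(x'),\ell_{t',x,y}(x'))=\lambda(v(t,t'),v(x,x')).$$
\end{lem}
\pr
In $\Gamma(N)$ take $\delta>\Gamma(M)$, and then $\gamma>\Gamma(N)\cap\dcl(M\delta)$. By o-minimality $\tp(\delta,\gamma/M)$ is $A$-invariant. Let $B=At_0x_0y_0$, and consider the left-hand side at $(t_0,x_0,y_0)$ as a function of $t'\in S_\delta(t_0)$ and $x'\in S_\gamma(x_0)$. By Lemma \ref{sphere}, elements of $\Gamma$ definable over $Bt'$ are definable over $B\delta$, so $\gamma\notin\acl(Bt')$. By the same lemma the function does not depend on $x'$, and then not on $t'$ either. By Lemma \ref{generic}, this property and the constant value persist for $(t,x,y)$ in a box of $M$. So on this box they hold for all large $\delta\in\Gamma(M)$ and all $\gamma$ large with respect to $\delta$.
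\qed

\subsection{Functions on finitely branching cones}

In this subsection $V$ and $V'$ are thick cones with metrics into a densely ordered $\Gamma$.

\begin{rem}\label{outer}
Finitely many proper subballs of an open ball $D$ lie in one proper subball. So in any finite definable partition of $D$, exactly one piece contains the complement in $D$ of a proper subball. We call it the \emph{outer piece}.
\end{rem}

\begin{rem}\label{comb}
Suppose each node of $V$ has $q<\infty$ cones. By induction on $n$, a finite subset of $V$ which meets at most $n$ spheres around each of its points has at most $q^n$ elements. So an infinite subset meets, for each $n$, $n$ spheres with a common centre.
\end{rem}

\begin{prop}\label{inj}
Suppose each node of $V$ and of $V'$ has exactly $q<\infty$ cones. Let $f:V\to V'$, the metrics and $c\in V$ be definable over $B$, and let $\gamma\in\Gamma\setminus\acl(B)$. If $f$ has finite fibres on $S=S_\gamma(c)$, then $f$ is injective on $S$.
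\end{prop}
\pr
By Lemma \ref{sphere}, all points of $S$ have the same type over $B\cup\Gamma$. We refer to this as homogeneity.

\step{1} For $x\in S$ and $\eta\geq\gamma$, the image $Y$ of $D=B_{>\eta}(x)$ is an open ball.

The set $Y$ is infinite, so it has an interior point. By homogeneity it is open, and its maximal balls all have the same radius and are all open or all closed. They are finite in number: otherwise, as $q$ is finite and $\Gamma$ is dense, $Y$ would split arbitrarily many disjoint balls. So $Y$ is a finite disjoint union of open balls of that radius. Their preimages partition $D$. Belonging to the outer piece of one's own ball is a $B\eta$-definable property of points of $S$. By homogeneity there is only one piece.
\smallqed

\step{2} $f$ is injective on each cone of $S$.

Let $\eta>\gamma$ and $E=B_{\geq\eta}(x)\subseteq S$. As fibres are finite, $f(E)$ is the intersection of the chain of open balls $f(B_{>\eta'}(x))$, $\gamma\leq\eta'<\eta$. If $f(E)=f(B_{>\eta'}(x))$ for some $\eta'$, then by homogeneity the infinitely many closed balls of radius $\eta$ in $B_{>\eta'}(x)$ have the same image, which is impossible. So the chain has no least member, and the infinite set $f(E)$ is a closed ball. It is covered by the images of the $q$ cones of $E$. Each image is an open ball, hence lies in one of the $q$ cones of $f(E)$. So these images are disjoint, and $f$ separates points at distance $\eta$.
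\smallqed

It remains to separate the cones of $S$. Let $y\in f(S)$. As fibres are finite, $\gamma=\psi(y)$ for a $B$-definable $\psi$. By Remark \ref{comb} and compactness, there are $c'\in V'$ and as many conjugates $y_i$ of $y$ over $B$ as we wish, with the $\psi(y_i)$ distinct and the $v(y_i,c')$ distinct. After conjugation, we may therefore assume that $\gamma$ and $\eta:=v(y,c')$ are both outside $\acl(Bc')$. By Lemma \ref{sphere}, $f(S)\subseteq S':=S_\eta(c')$ and $\eta\in\dcl(Bc'\gamma)$. By exchange $f(S)$ is definable over $Bc'\eta$, so it equals $S'$. The images of the $q-1$ cones of $S$ thus cover the $q-1$ cones of $S'$, and by Fact 1 each lies in one of them. So they are disjoint.
\qed

\subsection{Definition and existence of local planes}

\begin{defi}\label{plane}
A \emph{local plane} consists of the following definable data: a thick cone $V$ with a metric $v$, a point $0\in V$, a map $F:V^3\to V$, a continuous non-decreasing $\rho:\Gamma\to\Gamma$, and a $\Gamma$-valued function $\lambda(\delta,\gamma)$ defined for $\gamma>\rho(\delta)$. With lines defined as above, we require:
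\begin{itemize}
\item[(P0)] $\Gamma$ is dense, and all nodes of $V$ have the same number $q\in\mathbb N\cup\{\infty\}$ of cones.
\item[(P1)] $F(t,\cdot,x)$ is a bijective isometry, and $F(0,u,x)=F(t,u,0)=u$.
\item[(P2)] $v(F(t,u,x),F(t',u,x'))\geq\min(v(t,t'),v(x,x'))$.
\item[(P3)] If $x\neq x'$ and $\gamma=v(x,x')>\rho(\delta)$, then $v(\ell_{t,x,y}(x'),\ell_{t',x,y}(x'))$ is less than, equal to or greater than $\lambda(\delta,\gamma)$ according as $v(t,t')$ is less than, equal to or greater than $\delta$.
\item[(P4)] $\lambda$ is strictly increasing in each variable, $\lambda(\delta,\gamma)\geq\gamma$, and the range of $\lambda(\delta,\cdot)$ is a final segment of $\Gamma$.
\item[(P5)] If $x\neq x'$ and $\gamma=v(x,x')>\rho(o)$, then $t\mapsto\ell_{t,x,y}(x')$ maps $V$ onto $B_{\geq\lambda(o,\gamma)}(y)$, injectively if $q$ is finite.
\end{itemize}
\end{defi}

\begin{exa}
Let $V$ be the valuation ring of an algebraically closed valued field. Then $F=u+tx$ gives a local plane with $\lambda=\delta+\gamma$. In characteristic $p$, so does $F=u+tx^p+t^px$, with $\lambda=p\delta+\gamma$ and $\rho(\delta)=\delta$. The second example shows that the threshold $\rho$ is needed.
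\end{exa}

In a local plane we write $v(x)$ for $v(x,0)$, and we fix a point $1$ with $v(1)=o$. Let $\ell$ be a line of slope $t$ and $\gamma=v(x,x')$. Comparing $\ell$ with a line of slope $0$ gives
$$v(\ell(x),\ell(x'))\geq\lambda(o,\gamma)\ \mbox{ if }\gamma>\rho(o),\qquad
v(\ell(x),\ell(x'))=\lambda(v(t),\gamma)\ \mbox{ if }t\neq0,\ \gamma>\rho(v(t)).\eqno(\star)$$
So if $t\neq0$, the image of a ball around $x$ accumulates at $\ell(x)$, hence contains a ball around $\ell(x)$. It follows that $\ell$ maps small balls around $x$ bijectively onto balls. By (P3), distinct lines never agree on a ball. Hence a structure with a local plane is not linear.

\begin{prop}\label{exist}
If $\CM$ has a proper web, it has a local plane.
\end{prop}
\pr
We start from Lemmas \ref{isom} and \ref{lambda}. By properness $\lambda(\delta,\gamma)\neq\infty$ for $\delta$ large and $\gamma$ large with respect to $\delta$. As lines are isometries, $\lambda(\delta,\gamma)\geq\gamma$. Increasing $\rho$ and raising $o$, we may assume by the monotonicity theorem that $\rho$ and all the $\lambda(\delta,\cdot)$ are increasing bijections onto final segments of $\Gamma$.

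\step{1} $\lambda(\cdot,\gamma)$ is non-decreasing, and is constant on no infinite interval.

Fix $x,y,x'$ with $v(x,x')=\gamma$, and put $g(t)=\ell_{t,x,y}(x')$. Two slopes at distance greater than $\delta$ are both at distance $\delta$ from a third. So their images are at distance at least $\lambda(\delta,\gamma)$, which gives the first assertion. Suppose $\lambda(\cdot,\gamma)=\mu$ on an infinite interval $[\delta,\delta']$, and choose $\delta''>\delta$ with $[\delta'',\delta']$ infinite. Then $g$ maps $B_{\geq\delta}(t_0)$ into a closed ball of radius $\mu$, and sends points whose distance is in $[\delta,\delta']$ to distinct cones of that ball. Two closed balls of radius $\delta''$ at distance $\delta$ thus give two disjoint infinite definable sets of cones. This contradicts Fact \ref{basic}(2).
\smallqed

\step{2} After raising $o$, $\Gamma$ is dense.

Otherwise, by o-minimality, every large $\delta$ has a successor $\delta^+$. Take $\delta,\gamma$ as in the proof of Lemma \ref{lambda}. Neither $\delta$ nor $\delta^+$ is algebraic over $M\gamma$, so Fact 1 and the monotonicity theorem give $\lambda(\delta,\gamma)<\lambda(\delta^+,\gamma)$. Increasing $\rho$ and $o$, we get this whenever $\gamma>\rho(\delta^+)$. Then $\mu(\delta):=\lambda(\delta,\rho(\delta)^+)$ satisfies
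$$\mu(\delta)<\lambda(\delta,\rho(\delta^+)^+)<\mu(\delta^+).$$
But $\mu$ is eventually an increasing bijection between intervals, so it preserves successors.
\smallqed

Now (P4) holds and $\rho$ is continuous. In (P3) only the case $v(t,t')>\delta$ needs comment. Choose $\delta''$ strictly between $\delta$ and $v(t,t')$ with $\rho(\delta'')<\gamma$, and use a third slope at distance $\delta''$ from $t$ and $t'$. For (P0), take $\gamma>\Gamma(M)$, apply Lemma \ref{generic} to the sets $\{y;\ B_{\geq\gamma}(y)$ has at least $n$ cones$\}$, and raise $o$ using saturation.

\step{3} After raising $o$, whenever $x\neq x'$ and $\gamma=v(x,x')>\rho(o)$, the map $t\mapsto\ell_{t,x,y}(x')$ sends $V_1$ onto a closed ball of radius $\lambda(o,\gamma)$, injectively if $q$ is finite.

Let $A'=Ax_0y_0$, $\eps\models x_0^+$, $\gamma=v(x_0,\eps)$ and $g(t)=\ell_{t,x_0,y_0}(\eps)$ for $t\in V_1(N)$. The image of $g$ splits at most $n$ disjoint balls, for some $n$. Take $n+1$ realizations $t_i\in M$ of $\tp(t_0/A')$, and $\delta\in\Gamma(M)$ greater than their mutual distances. The balls $B_{\geq\lambda(\delta,\gamma)}(g(t_i))$ are disjoint, so one of them lies in the image. By invariance of $\tp(\eps/M)$ and by (P3), $g$ maps $B_{\geq\delta}(t_0)$ onto $B_{\geq\lambda(\delta,\gamma)}(g(t_0))$ for all large $\delta\in\Gamma(M)$.

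Suppose $q$ is finite. Choose $\eta\in\Gamma(M)$ outside $\acl(A't_0\eps)$, so large that $S_\eta(t_0)$ consists of realizations of $\tp(t_0/A')$. As $g$ is injective on $V_1(M)$, some point of this sphere lies in a finite fibre, hence all do. By Proposition \ref{inj} in $\CN$, $g$ is injective on the sphere. By invariance it is injective on $B_{\geq\delta}(t_0)(N)$ for large $\delta\in\Gamma(M)$.

Name such a ball. By Corollary \ref{spread}(2), these conclusions hold for all $(x,y)$ near $(x_0,y_0)$ and $x'\neq x$ near $x_0$. By (P3) they pass to smaller closed balls of slopes.
\smallqed

Finally write $F_{t,x}=F(t,\cdot,x)$, and replace $F_{t,x}$ by $F_{t_0,x}^{-1}F_{t,x}F_{t,x_0}^{-1}F_{t_0,x_0}$. Put $V=V_2$ and $0=u_0$, and identify $(V_1,t_0)$ and $(V_3,x_0)$ with $(V,0)$ by definable isometries. Then (P1) and (P2) follow from Lemma \ref{isom}. The new lines are the images of the old ones under $(x,y)\mapsto(x,F_{t_0,x}^{-1}(y))$, which is an isometry for each fixed $x$. So (P3) is preserved, and Fact 3 becomes (P5).
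\qed

\section{Local planes branch infinitely}

In Sections 4 to 6 we work in a local plane. It is defined over $A$, and $0,1\in A$.

\begin{theo}\label{infinite}
Every node of $V$ has infinitely many cones.
\end{theo}
\pr
Suppose $q$ is finite. Put $j(x)=F(1,0,x)$ and consider the ``parabola'' $h(x)=F(j(x),0,x)$.

\step{1} There is $x_1\in V$, generic over $A$, such that every line through $(x_1,h(x_1))$ meets the graph of $h$ in a finite set.

Let $\Sigma$ be the set of $(t,u)$ such that $F(t,u,\cdot)$ agrees with $h$ on an infinite set. For $(t,u)\in\Sigma$, take $x$ in this set generic over $Atu$. The line has the same germ as $h$ at $x$, so $(t,u)\in\dcl(Ax)$. Counting dimensions gives $(t,u)\in\acl(A)$. So $\Sigma$ is finite. If a line agreed with $h$ on a punctured neighbourhood of $0$, then $u=0$ by continuity, and $j(x)=t$ on a punctured neighbourhood of $0$ by the injectivity in (P5). This contradicts $(\star)$. So any generic $x_1$ close to $0$ will do.
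\smallqed

By Corollary \ref{spread}(2) and saturation, there is a ball $D\ni x_1$, of radius greater than $\rho(o)$, in which all pairs of distinct points have the same type over $A$. Take $x_2\neq x_1$ in $D$, and put $e=x_1\wedge x_2$ and $\gamma=v(x_1,x_2)$. By $(\star)$ and (P2), both $h(x_1)$ and $h(x_2)$ are at distance at least $\lambda(o,\gamma)$ from $F(j(x_1),0,x_2)$. By (P5), exactly one line passes through $(x_1,h(x_1))$ and $(x_2,h(x_2))$. Let $t$ be its slope. By uniqueness, {\bf some automorphism over $At$ exchanges $x_1$ and $x_2$}.

Define $Q:V\to V$ by $F(t,Q(x),x)=h(x)$. Then $x_1$ and $x_2$ lie in the same finite fibre of the $At$-definable map $Q$.

\step{2} $e\notin\acl(At)$.

Otherwise $(t,e)$ satisfies a formula $\theta$ over $A$ such that each $\theta(t',\cdot)$ defines at most $n$ nodes. By the choice of $D$, every node $e'\subseteq D$ satisfies $\exists t'\,\theta(t',e')$. Take disjoint balls $D_i\subseteq D$, and distinct $\gamma_j\in\Gamma$ greater than all their radii $(i,j\in\omega)$. Let $X_i$ be the set of $t'$ related by $\theta$ to a node inside $D_i$, and $Y_j$ the set of $t'$ related to a node of radius $\gamma_j$. These sets contradict Fact \ref{basic}(5).
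\smallqed

\step{3} There are $c\in V$ and $\eta\in\Gamma\setminus\acl(Atc)$ such that $x_1,x_2\in S_\eta(c)$.

Conjugates are taken over $At$. Suppose first that $e$ has infinitely many pairwise disjoint conjugates. By Remark \ref{comb} and compactness, as many of them as we wish lie in distinct spheres with a common centre $c$. One of these spheres has its radius outside $\acl(Atc)$, and after conjugation it contains $e$.

Suppose now that there is no such family. If the cone of $x_1$ or of $x_2$ at $e$ contained a conjugate of $e$, then by symmetry both would. Every conjugate would then contain two disjoint ones, against our assumption. By Fact 2 and Ramsey's theorem there is an infinite chain of conjugates. By compactness there is a chain as long as we wish, having a least member; take $c$ in it. Some other member is not algebraic over $Atc$, and after conjugation this member is $e$. Then $c$ lies in a conjugate strictly inside $e$, so not in the cone of $x_1$ or $x_2$. Take $\eta=\gamma$.
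\smallqed

All points of $S_\eta(c)$ have the type of $x_1$ over $At$, so they lie in finite fibres of $Q$. By Proposition \ref{inj}, $Q$ is injective on $S_\eta(c)$. But $Q(x_1)=Q(x_2)$.
\qed

\section{Existence of limits}

We say that a property holds \emph{eventually} if it holds on a punctured neighbourhood of $0$. Let $V_\delta$ now denote the set of open balls of radius $\delta$ in $V$. The aim of this section is to show that definable functions into $V_\delta$ are eventually constant.

\subsection{Leading terms}

\begin{lem}\label{orth}
Let $k$ and $k'$ be definable sets of cones, each at a single node, and let $\varphi(a,x)\in k'$ be a definable function of $a\in k$ and $x\neq0$ near $0$. Then the map $\varphi(\cdot,x)$ is eventually independent of $x$.
\end{lem}
\pr
A definable map from $k$ or $k'$ to $\Gamma\cup\{\infty\}$ has finite image. Otherwise, by saturation, we could cut the image into two infinite parts, against Fact \ref{basic}(2). Fix $a$, and apply this to $b\mapsto\sup\{v(x);\ \varphi(a,x)=b\}$. Some fibre of $\varphi(a,\cdot)$ accumulates at $0$, so it contains a largest punctured ball of $V$ around $0$. The radius of this ball takes finitely many values as $a$ varies.
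\qed

For $x\neq0$ let $\rv(x)=B_{>v(x)}(x)$. Let $\RV$ be the set of these cones, $v(r)$ the radius of $r\in\RV$, and $\RV_\gamma$ the set of those of radius $\gamma$. By Theorem \ref{infinite} each $\RV_\gamma$ is strongly minimal. Put $k=\RV_o$. We say \emph{deep} for ``of large enough radius''.

By (P3) and $(\star)$, the formula
$$m(\rv(t),\rv(x))=\rv(F(t,0,x))$$
defines a map $m:\RV_\delta\times\RV_\gamma\to\RV_{\lambda(\delta,\gamma)}$ for $\gamma>\rho(\delta)$. It is bijective in the first variable, by (P3) and (P5). For fixed $s$ and large $\gamma$, the map $m(s,\cdot)$ is bijective too, by the remark after $(\star)$. So for $a\in k$ and deep $r$ we can define $a\cdot r\in\RV_{v(r)}$ by
$$m(\rv(1),a\cdot r)=m(a,r).$$
The map $a\mapsto a\cdot r$ is a bijection from $k$ onto $\RV_{v(r)}$. We do not need it to be a group action.

\begin{lem}\label{equiv}
There are $\delta_1\in\Gamma$, a definable non-decreasing $\rho_1\geq\rho$ on $]\delta_1,\infty[$, and maps $\theta,\theta':k\to k$ such that, whenever $v(s)>\delta_1$ and $v(r)>\rho_1(v(s))$, the map $m(s,\cdot)$ is a bijection $\RV_{v(r)}\to\RV_{\lambda(v(s),v(r))}$ and, for all $a\in k$,
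$$m(s,a\cdot r)=\theta(a)\cdot m(s,r),\qquad m(a\cdot s,r)=\theta'(a)\cdot m(s,r).$$
\end{lem}
\pr
For $s$ deep and $r$ deep with respect to $s$, the two equations define maps $\theta_{s,r},\theta'_{s,r}:k\to k$. By Lemma \ref{orth} they do not depend on $r$ for deep $r$. By the same lemma the resulting maps do not depend on $s$ for deep $s$. The radius beyond which all the assertions hold is a definable function of $s$. By Lemma \ref{sphere} it depends only on $v(s)$ for deep $s$, and the monotonicity theorem gives $\rho_1$.
\qed

\subsection{Bounded functions}

The next lemma plays the role of the linearity of definable curves in $\RV\times\RV$, proved for $C$-minimal fields in \cite{J1}.

\begin{lem}\label{bounded}
Let $\beta\in\Gamma$, and let $w$ be a definable function from a punctured neighbourhood of $0$ to $\RV$, with $\delta_1<v(w(x))\leq\beta$. Then $v(w(x))$ is eventually constant.
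\end{lem}
\pr
By Lemma \ref{sphere}, $v(w(x))=\sigma(v(x))$ eventually, for a definable $\sigma$. Suppose that $\sigma$ is strictly monotone on a final segment.

\step{1} $w(x)$ eventually depends only on $\rv(x)$.

By compactness it suffices to treat a sphere $S=S_\gamma(0)$ with $\gamma$ not algebraic over the parameters. Its points all have the same type over these parameters and $\gamma$. If one cone of $S$ had an infinite image, every cone of $S$ would have a cofinite image in $\RV_{\sigma(\gamma)}$. The fibres of $w$ would then split arbitrarily many cones. So the fibres of $w$ partition each cone into finitely many pieces. Some point of $S$ lies in the outer piece of its cone, hence every point does.
\smallqed

We now write $w(r)$ for deep $r\in\RV$. By Lemma \ref{orth} there is $\theta'':k\to k$ with $w(a\cdot r)=\theta''(a)\cdot w(r)$ for all $a$ and deep $r$.

Fix $s_1,s_2\in\RV$ with $\delta_1<v(s_1)<v(s_2)$. For deep $r$ define $\pi(r)$ by $m(s_1,\pi(r))=m(s_2,r)$. Then $v(\pi(r))>v(r)$ by (P4), and $\pi(a\cdot r)=a\cdot\pi(r)$ by the first equation of Lemma \ref{equiv}.

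Fix $\eta_1>\rho_1(\beta)$, and $e_0\in\RV$ of radius $\eta_0>\lambda(\beta,\eta_1)$. By (P4) and Lemma \ref{equiv}, for deep $r$ there is a unique $e(r)\in\RV$ of radius greater than $\eta_1$ such that
$$m(w(r),e(r))=m(w(\pi(r)),e_0).$$
If $r$ is replaced by $a\cdot r$, then $w(r)$ and $w(\pi(r))$ are both multiplied by $\theta''(a)$. With $e(r)$ unchanged, both sides are then multiplied by $\theta'(\theta''(a))$. Hence $e(a\cdot r)=e(r)$, that is, $e(r)$ depends only on $v(r)$.

It follows that the radius of $e(r)$ is a constant $\eta$ for deep $r$. Otherwise it would be an injective function of $v(r)$ on a final segment, and the union of the corresponding cones $e(r)$ would split infinitely many spheres of centre $0$. So for deep $r$,
$$\lambda\big(\sigma(v(r)),\eta\big)=\lambda\big(\sigma(v(\pi(r))),\eta_0\big).$$
For $\gamma>\rho(\beta)$, (P3) and (P5) show that $\lambda(\cdot,\gamma)$ maps $[o,\beta]$ onto an interval, so it is continuous there. By o-minimality $\sigma$ has a limit $\beta'\leq\beta$ at $\infty$. Letting $v(r)$ tend to $\infty$ we get $\lambda(\beta',\eta)=\lambda(\beta',\eta_0)$, so $\eta=\eta_0$. Then $\sigma(v(r))=\sigma(v(\pi(r)))$ for deep $r$, which contradicts strict monotonicity.
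\qed

\begin{theo}\label{limit}
For $\delta\in\Gamma$, every definable function $\varphi$ from a punctured neighbourhood of $0$ to $V_\delta$ is eventually constant.
\end{theo}
\pr
Suppose not.

\step{1} One can definably attach to each $x\neq0$ near $0$ two distinct cones $c(x),c'(x)$ at a common node, whose radius is at most $\delta$ and is not eventually constant.

Let $\CC$ be the definable chain of those balls of $V$ which eventually contain $\varphi(x)$. Each member of $\CC$ contains $\varphi(x)$ or is disjoint from it.

Suppose that eventually some $b\in\CC$, depending on $x$, is disjoint from $\varphi(x)$. Take the node at which $\varphi(x)$ and $b$ separate, and the two cones containing them. These do not depend on the choice of $b$. For $x'$ close enough to $0$, the node attached to $x'$ lies inside $b$, so it has a greater radius.

Otherwise $b=\bigcap\CC$ eventually contains $\varphi(x)$. By o-minimality it is a ball, hence the least member of $\CC$. By Lemma \ref{orth} it is not closed. Fix $c_0\in b$. As $\varphi$ is not eventually constant, eventually $c_0\notin\varphi(x)$. Take the node at which $\varphi(x)$ and $c_0$ separate, and the two cones containing them. If its radius were eventually constant, this node would be a member of $\CC$ smaller than $b$.
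\smallqed

Fix $x_1\neq0$ with $\gamma_1:=v(x_1)>\max(\rho(\delta),\delta_1)$, and put
$$t\ominus t'=\ell_{t',x_1,y}(0),\quad\mbox{where }y=F(t,0,x_1).$$
Suppose $v(t,t')=\eta\leq\delta$. Since $\ell_{t,x_1,y}(0)=0$, (P3) gives $v(t\ominus t')=\lambda(\eta,\gamma_1)$. By (P1) and (P3), $\rv(t\ominus t')$ does not change when $t$ or $t'$ moves in its open ball of radius $\eta$. So $w(x)=\rv(t\ominus t')$, for $t\in c(x)$ and $t'\in c'(x)$, is well defined. Its radius lies in $]\delta_1,\lambda(\delta,\gamma_1)]$ and is not eventually constant. This contradicts Lemma \ref{bounded}.
\qed

\section{Construction of the field}

We first change the horizontal coordinate. By $(\star)$, $j=F(1,0,\cdot)$ maps a small closed ball around $0$ bijectively onto a closed ball $V'\ni0$, and transforms distances by $\lambda(o,\cdot)$. Replace $F(t,u,x)$ by $F(t,u,j^{-1}(x))$, for $x\in V'$, and change $\lambda$ and $\rho$ accordingly. Then (P1), (P3), (P4), (P5) and $(\star)$ hold for abscissas in $V'$, and now
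$$\lambda(o,\gamma)=\gamma.$$
Theorem \ref{limit}, which does not mention $F$, is unaffected. Call a map $f$ \emph{short} if $v(f(x),f(x'))\geq\min_iv(x_i,x'_i)$. By $(\star)$, lines are locally short, and lines of slope $1$ are local isometries.

\subsection{Tangent groups}

Fix $\eps\in N$ realizing $0^+$, put $\gamma=v(\eps)$, and fix $\delta\in\Gamma(M)$. For $z,z'\in V(N)$ write $z\equiv z'$ if $v(z,z')>\lambda(\delta,\gamma)$. For $y,s\in V(M)$ put
$$\Omega_y=\{z\in V(N)\cap\dcl(M\eps);\ v(z,y)\geq\gamma\},\qquad G_y=\Omega_y/{\equiv},\qquad\tau_s(z)=F(s,z,\eps).$$
Each $\tau_s$ is an isometry sending $\Omega_y$ into itself, so it acts on $G_y$. By (P3), $\tau_s(z)\equiv\tau_{s'}(z)$ iff $v(s,s')>\delta$.

\begin{lem}\label{group}
Let $y\in V(M)$ be generic over $A$. Then $\tau_s(y)+z:=\tau_s(z)$ defines a group law on $G_y$, with neutral element $y$.
\end{lem}
\pr
Let $z,z'\in\Omega_y$. By (P3) and (P5), the set of $s\in V(N)$ with $F(s,z,\eps)\equiv z'$ is an open ball of radius $\delta$. It is definable over $M\eps$, so by Theorem \ref{limit} it is a ball of $M$. Thus exactly one of the maps induced by the $\tau_s$ on $G_y$ sends $z$ to $z'$.

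It remains to show that these maps are closed under composition, for they then form a group acting regularly. Given $s,t\in V(M)$, choose $r\in V(M)$ with $\tau_s\tau_t(y)\equiv\tau_r(y)$. Moving $r,s,t$ in their open balls of radius $\delta$, we may take them generic over $Ay$. Name $\delta$. By Lemma \ref{generic}, $\tau_s\tau_t(z)\equiv\tau_r(z)$ for all $z\in\Omega_y$.
\qed

\begin{lem}\label{hom}
Let $a\in V(M)^n$ be generic over $A'\supseteq A$. Let $f$ be $A'$-definable and short near $a$, and suppose that $f(a)\in V$ is generic over $A$. Then $f$ induces a homomorphism $G_{a_1}\times\dots\times G_{a_n}\to G_{f(a)}$.
\end{lem}
\pr
As $f$ is short, it induces a map. Given $s_1,\dots,s_n$, choose $r$ such that
$$f(\tau_{s_1}(z_1),\dots,\tau_{s_n}(z_n))\equiv\tau_r(f(z))$$
holds for $z=a$. As before, we may take $r,s_1,\dots,s_n$ generic over $A'a$ and name $\delta$. By Lemma \ref{generic} the relation holds for all $z\in\prod\Omega_{a_i}$, which is the assertion.
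\qed

Fix $(a,b)\in V'\times V$ generic over $A$, and write $\ell_t=\ell_{t,a,b}$. Define $u_1$ by $F(1,u_1,a)=b$, and put $g=F(1,\cdot,a)$. For $y,z$ near $b$ put
$$y\boxplus z=F(1,g^{-1}(z),\ell_1^{-1}(y)).$$
These choices do not depend on $\delta$.

\begin{lem}\label{lines}
The groups $G_a$ and $G_b$ are abelian, and $\boxplus$ induces the addition of $G_b$. Each $\ell_t$, $t\in V(M)$, induces a homomorphism $G_a\to G_b$, which depends only on the class of $t$ in $V_\delta$.
\end{lem}
\pr
The pair $(u_1,a)$ is generic over $A$. By Lemma \ref{hom}, $F(1,\cdot,\cdot)$ induces a homomorphism $G_{u_1}\times G_a\to G_b$. Its restrictions to the factors are induced by $g$ and $\ell_1$, which are isometries between balls of $M$, so they are isomorphisms. Hence $\boxplus$ induces a homomorphism $G_b^2\to G_b$ with $y\boxplus b=y$ and $b\boxplus z=z$. Therefore $y\boxplus z=y+z=z+y$ in $G_b$.

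If $v(t,t')>\delta$ and $x\in\Omega_a\setminus\{a\}$, then $v(\ell_t(x),\ell_{t'}(x))>\lambda(\delta,v(x,a))\geq\lambda(\delta,\gamma)$. So the induced map depends only on the class of $t$, and we may take $t$ generic over $Aab$. Write $\ell_t=F(t,u,\cdot)$. Then $(t,u,a)$ is generic over $A$, and Lemma \ref{hom} applies with $A'=Atu$.
\qed

\subsection{The rings $V_\delta$}

Let $\CH$ be the set of $M$-definable functions $f$, defined near $a$, such that $f(a)=b$ and $v(f(x),b)\geq v(x,a)$ near $a$. It contains the $\ell_t$. If it contains $f$ and $f'$, it contains $f\boxplus f'$ and $f\circ\ell_1^{-1}\circ f'$. Put $\xi=\tau_1(a)$, so that $v(\xi,a)=\gamma$.

\begin{lem}\label{tangent}
The map $t\mapsto\ell_t(\xi)$ induces a bijection $V_\delta\to G_b$. For $f\in\CH$, let $d_\delta(f)\in V_\delta$ be the class of the $t$ with $f(\xi)\equiv\ell_t(\xi)$. For such $t$ we have $f(x)\equiv\ell_t(x)$ for all $x\in\Omega_a$. Moreover $d_\delta(f)$ is definable uniformly in $\delta$ and in the parameters of $f$.
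\end{lem}
\pr
The first assertion follows from (P3), (P5) and Theorem \ref{limit}, as in Lemma \ref{group}. The relation $f(\xi)\equiv\ell_t(\xi)$ says that $\xi$ satisfies the formula
$$v(f(x),\ell_t(x))>\lambda(\delta,v(x,a)),$$
whose parameters are in $M$. Since $\xi$ realizes $a^+$, this means that the formula holds on a punctured neighbourhood of $a$, which is a definable condition. The formula then holds for every $x\in\Omega_a\setminus\{a\}$, and there $\lambda(\delta,v(x,a))\geq\lambda(\delta,\gamma)$.
\qed

\begin{theo}\label{rings}
The operations
$$s+t=d_\delta(\ell_s\boxplus\ell_t),\qquad st=d_\delta(\ell_s\circ\ell_1^{-1}\circ\ell_t)$$
make the $V_\delta$ a uniformly definable family of rings, with the classes of $0$ and $1$ as zero and unit. The projections $V_{\delta'}\to V_\delta$, $\delta'>\delta$, are homomorphisms. The ring $V_o$, which is the set of cones at the basis of $V$, is an algebraically closed field.
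\end{theo}
\pr
By Lemmas \ref{lines} and \ref{tangent}, $t\mapsto\ell_1^{-1}\circ\ell_t$ induces an injection of $V_\delta$ into the ring of endomorphisms of $G_a$. It sends $0$ and $1$ to zero and the identity, and the two operations to sum and composition. Given $t$, choose $t'$ with $\ell_{t'}(\xi)=-\ell_t(\xi)$ in $G_b$; then $t+t'=0$. So $V_\delta$ is a ring. The projections are homomorphisms because $d_{\delta'}(f)\subseteq d_\delta(f)$.

Let $t\neq0$ and $v(s)\geq v(t)$. By $(\star)$, $f=\ell_1\circ\ell_t^{-1}\circ\ell_s$ belongs to $\CH$. Hence
$$t\cdot d_\delta(f)=s\quad\mbox{in }V_\delta,\mbox{ for every }\delta.\eqno(\star\star)$$
In particular every non-zero element of $V_o$ has a right inverse, so $V_o$ is a division ring. It is strongly minimal by Theorem \ref{infinite}. An infinite $\omega$-stable division ring is commutative \cite{C} and algebraically closed \cite{Mac}.
\qed

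\subsection{The valued field}

\begin{theo}\label{field}
If $\CM$ is definably complete, then $V$ is the valuation ring of an algebraically closed valued field definable on a subset of $M^2$. The valuation induces the given $C$-relation on $V$.
\end{theo}
\pr
For $f\in\CH$ the cones $d_\delta(f)$, $\delta\in\Gamma$, form a definable chain, which has exactly one common point. So the operations of Theorem \ref{rings} lift to definable operations on $V$. They make $V$ a ring $R$, with the $V_\delta$ as quotients. Thus $v(s-t)=v(s,t)$, and the balls around $0$ are two-sided ideals. By $(\star\star)$, $tR=B_{\geq v(t)}(0)$ for $t\neq0$.

Suppose $ts=0$ with $s,t\neq0$. Then $r\mapsto tr$ has the infinite image $tR$, and each of its fibres contains a coset of the infinite group $sR$. This is impossible, so $R$ has no zero divisors.

Suppose that $r$ has an infinite centralizer. This definable additive subgroup contains a ball $I$ around $0$. For $c\in I\setminus\{0\}$ and $z\in R$ we have $zc\in I$, so $rzc=zcr=zrc$. Hence $r$ is central. If $r\neq0$ and $v(r)>o$, the powers of $r$ are distinct, so $r$ is central. The centre is therefore infinite, so every centralizer is infinite, and $R$ is commutative.

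Now $R$ is a domain in which $t$ divides $s$ iff $v(t)\leq v(s)$. So it is a valuation ring, and its valuation induces $C$. Its fraction field $K$ is the disjoint union of $R$ and of the inverses of the elements of $B_{>o}(0)\setminus\{0\}$, so it is definable on a subset of $M^2$. Inversion preserves Boolean combinations of balls and points. Hence every definable subset of $K$ is such a combination, and by saturation the valued field $K$ is $C$-minimal. A non-trivially valued $C$-minimal field is algebraically closed \cite[Theorem C]{HM}.
\qed

\section{The trichotomy}

\begin{theo}\label{main}
Let $\CM$ be a sufficiently saturated, dense, geometric $C$-minimal structure. Exactly one of the following holds.
\begin{itemize}
\item[(i)] $\CM$ is trivial.
\item[(ii)] $\CM$ is linear and not trivial, and some thick cone carries a definable group law.
\item[(iii)] $\CM$ is not linear, and there is a thick cone $V$ with a metric such that the sets $V_\delta$ form a definable projective system of rings. The ring $V_o$ of cones at the basis of $V$ is an algebraically closed field.
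\end{itemize}
In case (iii), if $\CM$ is definably complete, $V$ is the valuation ring of a definable algebraically closed valued field, whose valuation induces the given $C$-relation on $V$.
\end{theo}
\pr
If $\CM$ is not linear, it has a proper web by Lemma \ref{web}, so it is not trivial. Proposition \ref{exist} and Theorems \ref{rings} and \ref{field} give (iii) and the last assertion.

The group in (ii) is essentially due to Maalouf \cite{M1,M2}; we include a short proof from our definition of linearity. Non-triviality gives a set $A$ and elements $u_0,x_0,z_0$, pairwise generic over $A$, each algebraic over $A$ and the other two. After naming balls, $z_0=G(u_0,x_0)$ and $x_0=H(u_0,z_0)$, where $G(u,\cdot)$ and $H(u,\cdot)$ are locally inverse. Let $(t_0,y_0)$ realize $\tp(u_0,x_0/Az_0)$ independently from $(u_0,x_0)$ over $Az_0$. Then $F(t,u,x)=H(t,G(u,x))$ is a web. By linearity and Proposition \ref{exist} it is not proper.

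So in Lemma \ref{lambda} there are $\delta$ and $\gamma_1$ with $\lambda(\delta,\gamma)=\infty$ for $\gamma>\gamma_1$. Two lines through a point $(x,y)$, with slopes at distance $\delta$, then agree on $B_{>\gamma_1}(x)$. Using a third slope, the same holds for closer slopes. After raising $o$, two lines which meet are therefore equal. By Lemma \ref{isom} every line can then be written $F(t,u,\cdot)$ with $t$ prescribed, or with $u$ prescribed. As $H(t,\cdot)$ is locally injective,
$$F(t',u,\cdot)\circ F(t,u,\cdot)^{-1}\circ F(t,u',\cdot)=F(t',u',\cdot).$$
Hence the maps $\ell^{-1}\circ\ell'$, for lines $\ell$ and $\ell'$, form a definable group acting regularly on the thick cone $V_3$.
\qed

The first item of the next corollary strengthens the main theorem of \cite{DMa}.

\begin{cor}
Let $\CM$ be as in Theorem \ref{main}, and definably complete.
\begin{enumerate}
\item $\CM$ is not trivial iff some infinite thick cone carries a definable group law.
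\item $\CM$ is not linear iff some infinite thick cone is the valuation ring of a definable algebraically closed valued field.
\end{enumerate}
\end{cor}
\pr
Only the converses remain. In a group, two independent generic elements and their product witness non-triviality. In an infinite domain, the lines $y=tx+u$ form an almost normal family of dimension $2$.
\qed

\begin{cor}
Let $\CM$ be as in Theorem \ref{main}. Then $\CM$ is linear, hence trivial or with a definable group law on an infinite thick cone, in each of the following cases:
\begin{enumerate}
\item its theory is $\aleph_0$-categorical;
\item at each node, the set of cones is finite or is a locally modular strongly minimal set;
\item no branch of its tree contains a densely ordered infinite interval.
\end{enumerate}
\end{cor}
\pr
An $\aleph_0$-categorical theory interprets no infinite field, and a strongly minimal field is not locally modular. In the third case there is no local plane, by (P0).
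\qed

\end{document}
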